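\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\dd}{\,\mathrm d}
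\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Modified Scattering in the Energy Space]{Modified Scattering in the Energy Space for Perturbed One-Dimensional Cubic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of finite-energy solutions to
non-integrable perturbations of the defocusing cubic Schr\"odinger equation on
the line. No spatial weight is imposed, and neither the data nor the
perturbation need be small. For the model equation
\[
 i\partial_tu+\partial_x^2u=\abs u^2u+\abs u^4u,
\]
every $H^1$ solution is asymptotic in $H^1$ to a modified free wave with a
fixed Fourier amplitude $A$, which carries all the mass and energy. The phase
correction is $-\frac12A^2\log t$ plus a slowly varying term, which cannot be
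omitted even for the cubic equation. The result holds for every $C^2$
defocusing nonlinearity with a nonzero cubic term. If a localized quintic term
of either sign is added, an $H^1$-bounded solution has these asymptotics exactly
when it tends to zero in $L^\infty$. The main step is to show that the
Zakharov--Shabat scattering data, which are no longer conserved, have finite
total variation in $L^1$. This follows from an interaction Morawetz estimate
whose weight is adapted to the local mass.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A solution of the cubic nonlinear Schr\"odinger equation
\begin{equation}\label{eq:cubic}
 i\partial_tu+\partial_x^2u=\beta\abs u^2u,\qquad x\in\R,
\end{equation}
that spreads like a free wave sees its own density as a potential of size
$t^{-1}$. One therefore expects modified scattering: the modulus of
$\widehat u(t)$ converges, while its phase drifts logarithmically away from
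the free one. The basic questions are which solutions behave in this way, and
whether the answer survives when higher-order terms destroy the complete
integrability of \eqref{eq:cubic}.

\smallskip
For small and localized data the theory is well developed. It begins with the
modified wave operators of Ozawa \cite{O1991} and the asymptotics of Hayashi
and Naumkin \cite{HN1998}. Other proofs were given by Lindblad and Soffer
\cite{LS2006}, who included a quintic term, by Kato and Pusateri
\cite{KP2011}, and by Ifrim and Tataru \cite{IT2015}. Nguyen, Soffer, and Vu
\cite{NSV2026} added a localized term $\cW(x)\abs u^4u$. They proved modified
scattering for small data in $\Sigma=\{f\in H^1:xf\in L^2\}$ and described the
next-order effect of $\cW$. Their paper is our starting point. Large final
states in weighted spaces are treated in \cite{KM2025,SW2026}.

\smallskip
Inverse scattering gives access to large initial data when $\beta>0$. Deift
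and Zhou found the asymptotics of all solutions of \eqref{eq:cubic} in
$\Sigma$ \cite{DZ2003}. In \cite{DZ2002} they showed that these persist under
a perturbation $\varepsilon\abs u^lu$ with $l>7/2$, provided $\varepsilon$ is
small in terms of the weighted norm of the datum. Chen, Liu, and Tian
\cite{CLT2025} obtained the analogue for localized perturbations.

\smallskip
Much less is known in the energy space, where the equation is naturally posed
but no rate of decay is available. Unweighted scattering holds for defocusing
powers that are at least quintic \cite{N1999,D2016}, and the cubic power lies
well below this range. For \eqref{eq:cubic}, Planchon and Vega \cite{PV2009}
and Colliander, Grillakis, and Tzirakis \cite{CGT2009} proved global
space-time bounds. Ifrim and Tataru \cite{IT2023} conjectured that
one-dimensional cubic defocusing flows scatter for small data without
localization. They proved this for a class of Schr\"odinger equations, with
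scattering understood as global $L^6$ and bilinear $L^2$ bounds. Such bounds
do not identify an asymptotic state.

The closest result to ours is due to X.~Chen \cite{C2026} and concerns the
integrable equation \eqref{eq:cubic} with $\beta>0$. Chen showed that
$\sqrt{2t}\,\abs{u(t,2t\xi)}$ converges in $L^2_\xi$ for every $L^2$ datum,
and constructed an asymptotic phase from the datum. The same paper shows that
modified scattering with a fixed complex profile fails for some data in
$\bigcap_mH^m$. These arguments use the exact linear evolution of the
scattering data.

\medskip
The equation considered here is
\begin{equation}\label{eq:main}
 i\partial_tu+\partial_x^2u-\cN(\abs u^2)u+\cW(x)\abs u^4u=0,
 \qquad u(0)=u_0\in H^1(\R),
\end{equation}
where $\cN$ and $\cW$ are real-valued and
\begin{equation}\label{eq:assumptions}
 \cN\in C^2([0,\infty)),\quad \cN(0)=0,\quad \beta:=\cN'(0)>0,
 \qquad \cW\in H^1(\R),\quad \cW'\in L^1(\R).
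\end{equation}
This includes the cubic--quintic equation, saturable nonlinearities, and the
Deift--Zhou equation with $l\geq4$ and any coupling constant. It also includes
the equation of \cite{NSV2026} with $\beta>0$, whose drift term is removed by
a gauge transformation.

Our main result is Theorem~\ref{thm:main}. Suppose that $u$ is bounded in
$H^1$ and $\norm{u(t)}_\infty\to0$. Then there are a unique $A\geq0$ with
$A,\xi A\in L^2$ and a real function $\omega(t,\xi)$ such that
\begin{equation}\label{eq:intro-result}
 \Bigl\|u(t)-e^{it\partial_x^2}\cF^{-1}
 \Bigl[Ae^{-i\frac\beta2A^2\log t+i\omega(t)}\Bigr]\Bigr\|_{H^1}
 \longrightarrow0,
 \qquad
 \norm{A\,t\partial_t\omega(t)}_2\longrightarrow0
\end{equation}
as $t\to\infty$. The matching formula in physical space holds in $L^2$. By
Corollary~\ref{cor:all-data}, the two assumptions on $u$ hold automatically in
each of the following cases:
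\begin{enumerate}[label=\textup{(\alph*)}]
\item $\cN'\geq0$, $x\cW'(x)\geq0$ (for instance $\cW=0$), and
$u_0\in H^1$ is arbitrary;
\item $\cN'\geq0$ and $\norm{u_0}_2^4\norm{\cW'}_1\leq3$;
\item $\norm{u_0}_{H^1}$ is sufficiently small in terms of $\cN$ and $\cW$.
\end{enumerate}
To our knowledge, no asymptotic state was known for general $H^1$ solutions of
any non-integrable equation of this type, even for small data. For
\eqref{eq:cubic} itself, the Fourier-space convergence and the law for the
phase in \eqref{eq:intro-result} complement \cite{C2026}. Chen's
counterexample shows that $\omega$ cannot in general be independent of time.

\smallskip
The proof follows the Zakharov--Shabat scattering data of $u(t)$. Their
evolution under a perturbation is given by the formulas of Kaup and Newell
\cite{KN1978}, on which \cite{DZ2002,CLT2025} also rest. Those papers
integrate the formulas using $t^{-1/2}$ decay and uniform bounds for a
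Riemann--Hilbert problem, neither of which is available in $H^1$. We argue in
three steps.

First, we prove an interaction Morawetz estimate whose weight is a function of
$(x-y)\int_y^x\abs u^2$. This quantity is invariant under the scaling of
\eqref{eq:cubic}. The estimate controls the spread of frequencies on intervals
$J$ with $\abs J\int_J\abs u^2\leq1$, simultaneously for all lengths
$\abs J$.

Second, we show that the Morawetz dissipation dominates the time derivative of
the scattering data in $L^1$ of the spectral parameter. The Jost solutions
need not be bounded, but on each interval $J$ only their averages over
spectral windows of length $\abs J^{-1}$ matter, and these obey a universal
bound. No bootstrap is involved, and so no smallness is needed. The theorem of
F.~and M.~Riesz then prevents the mass from concentrating on a null set of
frequencies.

Third, we magnify the solution at the scale $\sqrt t$ around a typical ray.
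The scattering data converge to those of a self-similar solution of
\eqref{eq:cubic}. A rigidity statement identifies the weak limit of the
potentials, and conservation of mass makes the convergence strong. In the
integrable case, this use of magnification and mass appears in \cite{C2026}.
The phase law is obtained by passing to the limit in the Lax pair.

\medskip
Section~\ref{sec:morawetz} contains the Morawetz estimates.
Section~\ref{sec:data} proves that the scattering data converge.
Section~\ref{sec:rigidity} is devoted to the rigidity statement, and
Section~\ref{sec:scattering} derives \eqref{eq:intro-result}.

\smallskip
\textbf{Notations.}
We abbreviate $\norm f_{L^p(\R)}$ to $\norm f_p$ and use the unitary Fourier
transform
$\cF f(\xi)=\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\dd x$. The
uncentered Hardy--Littlewood maximal operator is $\cM$, the Hilbert transform
is $\cH$, and $\mathbb H^2$ is the Hardy space of the upper half-plane $\C_+$.
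We put
$\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$,
$\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, and
$\psi^*=\sigma_1\overline\psi$ for $\psi\in\C^2$. Implicit constants may
depend on $\cN$, $\cW$, and an upper bound for the $H^1$ norm of the solution.
Multiplying $u$ by $\sqrt{\beta/2}$, we assume in all proofs that $\beta=2$.
Then \eqref{eq:main} reads
\begin{equation}\label{eq:forced}
 i\partial_tu+\partial_x^2u=2\abs u^2u+Vu,
 \qquad V:=\cN(\abs u^2)-2\abs u^2-\cW\abs u^4.
\end{equation}

\section{Morawetz estimates}\label{sec:morawetz}

\subsection{Local theory, conservation, and decay}

Under \eqref{eq:assumptions} the nonlinearity is locally Lipschitz on $H^1$.
Hence \eqref{eq:main} is locally well posed in $H^1$, solutions continue as
long as they stay bounded, and data in $\Sigma$ give solutions that are
continuous in $\Sigma\subset L^1$; see \cite{Caz2003}. Set $\rho=\abs u^2$ and
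$j=2\Im(\overline uu_x)$. The mass and energy
\[
 M=\int\rho\dd x,\qquad
 E=\int\Bigl(\abs{u_x}^2+\int_0^\rho\cN(s)\dd s-\frac13\cW\rho^3\Bigr)\dd x
\]
are conserved. With the pressure
$p=2\int_0^\rho s\cN'(s)\dd s-\frac43\cW\rho^3$, we have in distributions
\[
 \rho_t+j_x=0,\qquad
 j_t+\partial_x\bigl(4\abs{u_x}^2-\rho_{xx}+p\bigr)=\frac23\cW'\rho^3.
\]
Let $\phi(t,x)$ be bounded and continuous, with $\phi_x\in L^\infty_{t,x}$,
$\phi_{xx}\in L^\infty_tL^2_x$, and $\phi_t\in L^\infty_t(L^2_x+L^\infty_x)$.
Mollifying and truncating $\phi$ gives, in integrated form,
\begin{equation}\label{eq:virial}
 \frac{\dd}{\dd t}\int\phi j\dd x
 =\int\Bigl[\phi_tj+\phi_x\bigl(4\abs{u_x}^2+p\bigr)+\phi_{xx}\rho_x
 +\frac23\phi\cW'\rho^3\Bigr]\dd x.
\end{equation}
Define
\[
 \cD_0=\int\bigl(\rho_x^2+\rho^3\bigr)\dd x.
\]
Applying $\norm f_\infty\leq\frac12\norm{f'}_1$ to $\rho^{5/2}$ and
$\rho^{3/2}$, we obtain
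\begin{equation}\label{eq:sup-bounds}
 \norm u_\infty^5\leq\cD_0,\qquad
 \norm\rho_\infty^3\leq\frac9{16}M\norm{\rho_x}_2^2.
\end{equation}

\begin{definition}\label{def:dispersive}
A solution $u\in C([0,\infty);H^1)$ of \eqref{eq:main} is \emph{dispersive} if
it is bounded in $H^1$ and $\norm{u(t)}_\infty\to0$ as $t\to\infty$.
\end{definition}

The next proposition adapts the interaction Morawetz estimate of
\cite{PV2009,CGT2009}. For the use of a reflected weight, compare
\cite{PV2012}.

\begin{proposition}\label{prop:morawetz}
Every dispersive solution satisfies $\int_0^\infty\cD_0\dd t<\infty$. In each
of the cases \textup{(a)}, \textup{(b)}, \textup{(c)} of
Section~\ref{sec:intro}, the solution is global and dispersive.
\end{proposition}

\begin{proof}
Let $\phi^0=\int\sgn(x-y)\rho(t,y)\dd y$. Then $\abs{\phi^0}\leq M$,
$\phi^0_x=2\rho$, and $\phi^0_t=-2j$. Since
$4\rho\abs{u_x}^2=j^2+\rho_x^2$, identity \eqref{eq:virial} becomes
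\begin{equation}\label{eq:morawetz-identity}
 \frac{\dd}{\dd t}\int\phi^0j\dd x
 =\int\Bigl(4\rho_x^2+2\rho p+\frac23\phi^0\cW'\rho^3\Bigr)\dd x.
\end{equation}
By \eqref{eq:sup-bounds}, the last term contributes at most
$M\norm{\cW'}_1\norm u_\infty\cD_0$ in absolute value. Also $p\geq\rho^2$ when
$\rho$ is small. Thus the right-hand side is at least $\cD_0$ whenever
$(1+M)\norm{u(t)}_\infty$ is small in terms of $\cN$ and $\cW$. Since
$\abs{\int\phi^0j}\leq M\norm u_{H^1}^2$, this proves the first assertion.

In case (c), the conservation laws and a continuity argument keep
$\norm{u(t)}_{H^1}$ small, and the same reasoning gives $\cD_0\in L^1_t$.

In cases (a) and (b), we have $\cN\geq0$, and
$\int_0^\rho s\cN'(s)\dd s\gtrsim\rho^2$ for $\rho$ in a bounded set. In case
(b), the bounds $\norm\cW_\infty\leq\frac12\norm{\cW'}_1$ and
$\int\rho^3\leq M^2\norm{u_x}_2^2$ give $E\geq\frac12\norm{u_x}_2^2$. The
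terms containing $\cW$ in \eqref{eq:morawetz-identity} are at most
$2M\norm{\cW'}_1\norm\rho_\infty^3\leq\frac{27}8\norm{\rho_x}_2^2$ in absolute
value. Hence $u$ is bounded in $H^1$ and $\cD_0\in L^1_t$.

In case (a), we have $\cW\leq0$, so $E\geq\norm{u_x}_2^2$ and
$p\gtrsim\rho^2$. Let $\widetilde u(t,x)=u(t,-x)$, with densities
$\widetilde\rho$ and $\widetilde j$, and put
$\phi^1=\int\sgn(x+y)\rho(t,y)\dd y$. Then $\phi^1_x=2\widetilde\rho$ and
$\phi^1_t=-2\widetilde j$. Moreover,
\[
 4\bigl|\partial_x(u\overline{\widetilde u})\bigr|^2
 =4\widetilde\rho\abs{u_x}^2+4\rho\abs{\widetilde u_x}^2
 +2\rho_x\widetilde\rho_x-2j\widetilde j,
\]
and the first two terms on the right have the same integral. Therefore
\[
 \frac{\dd}{\dd t}\int\phi^1j\dd x
 =\int\Bigl(4\bigl|\partial_x(u\overline{\widetilde u})\bigr|^2
 +2\widetilde\rho p+\frac23\phi^1\cW'\rho^3\Bigr)\dd x.
\]
Add this to \eqref{eq:morawetz-identity}. Because
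$\phi^0+\phi^1=2\sgn(x)\int_{\abs y<\abs x}\rho\dd y$, the sum of the terms
containing $\cW'$ is nonnegative. Again $\cD_0\in L^1_t$.

In all three cases $\norm{u(t)}_\infty^5$ is integrable, by
\eqref{eq:sup-bounds}. The solution is bounded in $H^1$ and Lipschitz in
$H^{-1}$, hence uniformly continuous in $L^\infty$. It follows that
$\norm{u(t)}_\infty\to0$.
\end{proof}

\subsection{A weight adapted to the local mass}

The quantity $\cD_0$ does not see the phase of $u$. To control the phase, set
\[
 s=\abs{x-y},\qquad \mu(x,y)=\Bigl|\int_y^x\rho\Bigr|,\qquad \Theta=s\mu,
\]
and
\[
 \cK(x,y)=2\rho(y)\abs{u_x(x)}^2+2\rho(x)\abs{u_x(y)}^2-j(x)j(y).
\]
Let $v=j/(2\rho)$ be the local frequency, with $v=0$ where $\rho=0$. For every
$\xi\in\R$, we have almost everywhere
\begin{align}
 \abs{u_x-i\xi u}^2&=(\abs u')^2+\rho(v-\xi)^2,\label{eq:polar}\\
 \cK(x,y)&=2\rho(x)\rho(y)\bigl(v(x)-v(y)\bigr)^2
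 +2\rho(y)\abs u'(x)^2+2\rho(x)\abs u'(y)^2.\label{eq:K-positive}
\end{align}
Fix a smooth nondecreasing function $\varphi$ on $[0,\infty)$ that equals the
identity on $[0,1]$ and is constant on $[2,\infty)$. Define
\[
 \cD_1=\iint\mu\,\varphi'(\Theta)\,\cK\dd x\dd y\geq0,
 \qquad \cD=\cD_0+\cD_1.
\]
These functionals are continuous on $H^1$ and bounded on bounded sets.

\begin{proposition}\label{prop:adapted}
Every dispersive solution satisfies $\int_0^\infty\cD\dd t<\infty$.
\end{proposition}

\begin{proof}
We apply \eqref{eq:virial} with the bounded weight
\[
 \phi(t,x)=\int\sgn(x-y)\,\varphi(\Theta)\,\rho(y)\dd y.
\]
The derivatives $\Theta_x$, $\Theta_y$, $\Theta_t$ are $\sgn(x-y)$ times
$\mu+s\rho(x)$, $-\mu-s\rho(y)$, and $s(j(y)-j(x))$, respectively. Using
$\rho_t=-j_x$ and integrating by parts in $y$ for the first formula, we find
\begin{align*}
 \phi_t&=-\int\varphi'(\Theta)\bigl[s\rho(y)j(x)+\mu j(y)\bigr]\dd y,\\
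 \phi_x&=\int\varphi'(\Theta)\bigl[\mu+s\rho(x)\bigr]\rho(y)\dd y,\\
 \phi_{xx}&=\int\Bigl\{\sgn(x-y)\Bigl[\varphi''(\Theta)\bigl(\mu+s\rho(x)\bigr)^2
 +2\varphi'(\Theta)\rho(x)\Bigr]+\varphi'(\Theta)s\rho_x(x)\Bigr\}\rho(y)\dd y.
\end{align*}
To justify these formulas, insert a smooth cutoff at $\abs y\sim R$ in the
definition of $\phi$. This adds a term $O(R^{-1})$ to $\phi_t$. The bounds
below hold for the integrals of the absolute values, so we may let
$R\to\infty$.

Fix $x$ and let $\Omega=\{y:\Theta\leq2\}$. On $\Omega$ we have
$\mu^2\leq\mu s\,\cM\rho(x)\leq2\cM\rho(x)$. Moreover, $\Theta$ is monotone in
$y$ on each side of $x$, and $s\rho(y)\leq\abs{\Theta_y}$. Hence
\begin{equation}\label{eq:Omega-one}
 \sup_\Omega\mu+\int_\Omega\rho(y)\dd y\lesssim\cM\rho(x)^{1/2},
 \qquad \int_\Omega s\rho(y)\dd y\leq4.
\end{equation}
Next, $\rho\geq\rho(x)/2$ within distance $h=\rho(x)/(2\cM\rho_x(x))$ of $x$.
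Thus $\frac12s\min\{s,h\}\rho(x)\leq\Theta\leq2$ on $\Omega$, which gives
\begin{equation}\label{eq:Omega-two}
 s\rho(x)^2\leq2\rho(x)^{3/2}+8\cM\rho_x(x),\qquad y\in\Omega.
\end{equation}
From \eqref{eq:Omega-one} and \eqref{eq:Omega-two},
\[
 \abs{\phi_t}\lesssim\abs j+1,\qquad
 \abs{\phi_x}\lesssim\cM\rho,\qquad
 \abs{\phi_{xx}}\lesssim(\cM\rho)^{3/2}+\cM\rho_x.
\]
In particular, $\phi$ is admissible in \eqref{eq:virial}. Since
$\abs p\lesssim\rho^2$, the maximal theorem and \eqref{eq:sup-bounds} give
\[
 \int\bigl(\abs{\phi_xp}+\abs{\phi_{xx}\rho_x}+\abs{\phi\cW'}\rho^3\bigr)\dd x
 \lesssim\cD_0.
\]
For the remaining terms, symmetrize the part containing $\mu$ in $x$ and $y$,
and use $4\rho\abs{u_x}^2-j^2=\rho_x^2$ in the part containing $s$. This
yields
\[
 \int\bigl(\phi_tj+4\phi_x\abs{u_x}^2\bigr)\dd x
 =\cD_1+\iint\varphi'(\Theta)s\rho(y)\rho_x(x)^2\dd x\dd y\geq\cD_1.
\]
Thus the bounded function $\int\phi j\dd x$ has derivative at least
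$\cD_1-C\cD_0$. Proposition~\ref{prop:morawetz} finishes the proof.
\end{proof}

\subsection{Decomposition of the perturbation}

Fix $u\in H^1$. For a compact interval $J$ and a real function
$\vartheta\in W^{1,1}(\R)$ supported in $J$, set
\[
 [\vartheta]_J=\norm{\widehat{\vartheta u}}_1+\abs J^{-1}\norm{\vartheta'}_1.
\]

\begin{lemma}\label{lem:decomposition}
Let $u\in H^1$ be nonzero, and let $V$ be as in \eqref{eq:forced}. There is a
Lipschitz partition of unity $(\chi_k)_{k\in\mathbb Z}$, with $\chi_k\geq0$
supported in a compact interval $J_k$, such that
\[
 \abs{J_k}\int_{J_k}\rho\dd x\leq1,\qquad
 \sum_k[\chi_kV]_{J_k}\lesssim\cD.
\]
\end{lemma}

\begin{proof}
Define $\ell(x)>0$ by $\ell\int_{x-\ell}^{x+\ell}\rho=1$. This is the
auxiliary length used in the theory of Schr\"odinger operators; see
\cite{Sh1995}. It is $1$-Lipschitz, because $\ell(x')>\ell(x)+\abs{x-x'}$
would make the product at $x'$ larger than the product at $x$. Hence
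$\tau(x)=\int_0^x\ell^{-1}$ is a bijection of $\R$, and
$\abs{\log\ell(x)-\log\ell(x')}\leq\abs{\tau(x)-\tau(x')}$. Put
\[
 \chi_k=\bigl(1-\abs{4\tau-k}\bigr)_+,\qquad J_k=\{\abs{4\tau-k}\leq1\}.
\]
For $x\in J_k$ we have $\frac14\ell(x)\leq\abs{J_k}\leq\ell(x)$. Consequently
$\abs{J_k}\int_{J_k}\rho\leq1$ and $\abs{\chi_k'}\leq4/\abs{J_k}$. Set
\[
 D_k=\abs{J_k}^{-5}+\int_{J_k}\rho_x^2\dd x
 +\iint_{J_k\times J_k}\mu\cK\dd x\dd y.
\]
Since $\ell^{-2}\leq2\cM\rho$, we have
$\abs{J_k}^{-5}\lesssim\int_{J_k}(\cM\rho)^3$. The intervals have bounded
overlap, and $\Theta\leq1$ on $J_k\times J_k$. Hence $\sum_kD_k\lesssim\cD$.

Because $\widehat\cW\in L^1$ and $\cW'\in L^1$, we have
$[\cW\vartheta]_J\lesssim[\vartheta]_J$. It therefore suffices to prove
\begin{equation}\label{eq:local-bound}
 [\chi_kg(\rho)]_{J_k}\lesssim D_k
\end{equation}
whenever $\abs{g(\rho)}+\rho\abs{g'(\rho)}\lesssim\rho^2$ on the range of
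$\rho$. Replacing $u(x)$ by $Lu(Lx)$ and $g(\rho)$ by $L^4g(L^{-2}\rho)$
preserves this hypothesis and multiplies both sides of \eqref{eq:local-bound}
by $L^5$. We may thus drop the index $k$ and assume that $\abs J=1$. Then
$m:=\int_J\rho\leq1\leq D$, and we may assume $m>0$. The constants in the rest
of the proof depend only on the bound for $g$.

Since $\rho=m$ at some point of $J$,
\begin{equation}\label{eq:local-sup}
 \sup_J\rho^{3/2}\leq m^{3/2}+\frac32\int_J\rho^{1/2}\abs{\rho_x}\dd x
 \lesssim(mD)^{1/2}.
\end{equation}
Given $x,x'\in J$, the points $y\in J$ with $\mu(x,y)\geq m/8$ and
$\mu(x',y)\geq m/8$ carry mass at least $m/2$. Therefore
$\int_J\mu(x,y)\rho(y)\dd y\geq m^2/16$, and
\[
 \frac{m^2}{32}\bigl(v(x)-v(x')\bigr)^2
 \leq\int_J\Bigl[\mu(x,y)\bigl(v(x)-v(y)\bigr)^2
 +\mu(x',y)\bigl(v(x')-v(y)\bigr)^2\Bigr]\rho(y)\dd y.
\]
Integrate this against $\rho(x)\rho(x')$ over $J\times J$. With
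$\xi=m^{-1}\int_J\rho v$, identities \eqref{eq:polar} and
\eqref{eq:K-positive} give
\begin{equation}\label{eq:spread}
 m^2\int_J\abs{u_x-i\xi u}^2\dd x\lesssim D.
\end{equation}
Let $f=e^{-i\xi x}\chi g(\rho)u$. Since
$\abs{\rho_x}\leq2\abs u\abs{u_x-i\xi u}$, estimates \eqref{eq:local-sup} and
\eqref{eq:spread} imply
\[
 \norm f_2\lesssim(mD)^{2/3}m^{1/2},\qquad
 \norm{f'}_2\lesssim(mD)^{2/3}m^{-1}D^{1/2}.
\]
Hence
\[
 \norm{\widehat f}_1\lesssim\norm f_2^{1/2}\norm{f'}_2^{1/2}
 \lesssim m^{5/12}D^{11/12}\leq D.
\]
Finally, $\norm{(\chi g(\rho))'}_1\lesssim D^{2/3}+D^{1/3}D^{1/2}\lesssim D$.
This proves \eqref{eq:local-bound}.
\end{proof}

\section{Convergence of the scattering data}\label{sec:data}

\subsection{The Zakharov--Shabat system}

We recall the direct scattering theory for $q\in L^1\cap L^\infty$; see
\cite{FT1987}. Consider
\begin{equation}\label{eq:ZS}
 \partial_x\psi=\sL\psi,\qquad \sL=-iz\sigma_3+Q,\qquad
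 Q=\begin{pmatrix}0&q\\\overline q&0\end{pmatrix},
 \qquad z=\lambda+i\eta.
\end{equation}
Let $Y(x,x_0;z)$ be the fundamental matrix that equals $I$ at $x=x_0$. Every
solution satisfies
\begin{equation}\label{eq:flux}
 \partial_x\bigl(\abs{\psi_1}^2-\abs{\psi_2}^2\bigr)=2\eta\abs\psi^2.
\end{equation}
For $\eta\geq0$, the Jost solutions $\psi^\pm$ are determined by
$e^{izx}\psi^-\to(1,0)$ as $x\to-\infty$ and $e^{-izx}\psi^+\to(0,1)$ as
$x\to+\infty$. These two normalized functions are bounded, analytic in $\C_+$,
and continuous up to $\R$. So is $a=\det(\psi^-,\psi^+)$, and $a\to1$ as
$\abs z\to\infty$. For real $z=\lambda$, the map $\psi\mapsto\psi^*$ preserves
solutions, and
\[
 (\psi^-,\psi^{-*})=(\psi^{+*},\psi^+)\,T,\qquad
 T=\begin{pmatrix}a&\overline b\\b&\overline a\end{pmatrix},
 \qquad \abs a^2-\abs b^2=1.
\]
Equivalently,
\begin{equation}\label{eq:jump}
 a\psi^{-*}=\overline b\psi^-+\psi^+,\qquad a\psi^{+*}=\psi^--b\psi^+.
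\end{equation}
The map $q\mapsto T$ is continuous from $L^1$ to $L^\infty_\lambda$, and the
operator norm $\abs T=\abs a+\abs b$ is at most $e^{\norm q_1}$. We write
$a[q]$, $b[q]$, and so on, to display the potential.

By \eqref{eq:flux}, the Weyl functions $\gamma_-=\psi^-_2/\psi^-_1$ and
$\gamma_+=\psi^+_1/\psi^+_2$ have modulus less than one. Hence
$a=\psi_1^-\psi_2^+(1-\gamma_+\gamma_-)$ has no zeros, and $\log\abs a$ is the
Poisson integral of
\[
 \nu(\lambda):=\log\abs{a(\lambda)}\geq0.
\]
In particular $\abs a\geq1$ in $\C_+$. The function $\gamma_-$ solves the
Riccati equation
\begin{equation}\label{eq:riccati}
 \partial_x\gamma=\overline q+2iz\gamma-q\gamma^2,
\end{equation}
and $\gamma_+(-x)$ solves it for the potential $-\overline q(-x)$. Define the
local spectral density
\[
 \varpi(x,\lambda)
 =\frac{\abs{\psi^-(x,\lambda)}^2+\abs{\psi^+(x,\lambda)}^2}{\abs{a(\lambda)}^2}.
\]

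\begin{lemma}\label{lem:weyl}
Let $\eta,h>0$. Suppose that $q$ is integrable on $[x-h,x]$ and that $\gamma$
solves \eqref{eq:riccati} there with $\abs\gamma\leq1$. Then
\begin{align}
 \abs{\gamma(x)}&\leq e^{-2\eta h}
 +\int_{x-h}^xe^{-2\eta(x-x')}\abs{q(x')}\dd x',\label{eq:weyl-small}\\
 \frac{1+\abs{\gamma(x)}}{1-\abs{\gamma(x)}}
 &\leq\frac1{\eta h}\exp\Bigl(\eta h+2\int_{x-h}^x\abs q\Bigr).
 \label{eq:weyl-gap}
\end{align}
If $q\in L^1\cap L^\infty$ and $J$ is an interval of length $1/\eta$ with
endpoint $x$, then
\begin{equation}\label{eq:density-bound}
 \frac1\pi\int\frac{\eta\,\varpi(x,\lambda')}{\abs{\lambda'-z}^2}\dd\lambda'
 \leq4\exp\Bigl(1+2\int_J\abs q\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:riccati} gives
$\abs\gamma'\leq\abs q(1-\abs\gamma^2)-2\eta\abs\gamma$ almost everywhere,
which implies \eqref{eq:weyl-small}. For
$\upsilon=(1-\abs\gamma)/(1+\abs\gamma)\in[0,1]$ it yields
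\[
 \upsilon'\geq-2\abs q\upsilon+\eta(1-\upsilon^2)
 \geq\eta-(2\abs q+\eta)\upsilon,
\]
and integration gives \eqref{eq:weyl-gap}. For real $z$, \eqref{eq:flux} shows
that $\abs{\psi^-_1}^{-2}=1-\abs{\gamma_-}^2$ and
$\abs{\psi^+_2}^{-2}=1-\abs{\gamma_+}^2$. Thus
\[
 \varpi\leq
 \frac{2(1-\abs{\gamma_+}^2)+2(1-\abs{\gamma_-}^2)}{\abs{1-\gamma_+\gamma_-}^2}
 \leq4\Re\frac{1+\gamma_+\gamma_-}{1-\gamma_+\gamma_-}.
\]
The right-hand side is a positive harmonic function in $\C_+$, so it dominates
the Poisson integral of its boundary values. It is at most
$4(1+\abs{\gamma_\pm})/(1-\abs{\gamma_\pm})$ for either sign. Now apply
\eqref{eq:weyl-gap} with $h=1/\eta$, to $\gamma_-$ if $J$ lies to the left of
$x$ and to the reflection of $\gamma_+$ otherwise.
\end{proof}

As in \cite{KVZ2018,KT2018}, the values of $a$ on the imaginary axis provide a
frequency-truncated energy. For $\kappa>0$, set
\[
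 \cE_\kappa[q]=\frac8\pi\int\frac{\kappa^2\lambda^2}{\kappa^2+\lambda^2}
 \nu(\lambda)\dd\lambda.
\]

\begin{lemma}\label{lem:trace}
For $q\in L^1\cap L^\infty$, we have $a=e^{\nu+i\cH\nu}$ on $\R$ and
\begin{equation}\label{eq:trace}
 \frac2\pi\int\nu\dd\lambda=\norm q_2^2,\qquad
 \Bigl|\cE_\kappa[q]-\int\frac{4\kappa^2\xi^2}{4\kappa^2+\xi^2}
 \abs{\widehat q}^2\dd\xi\Bigr|\leq\norm q_4^4.
\end{equation}
Moreover, $\cE_\kappa[q]=4\kappa^2\norm q_2^2-8\kappa^3\log\abs{a(i\kappa)}$.
\end{lemma}

\begin{proof}
Let $z=i\kappa$ and $R=(2\kappa+\partial_x)^{-1}$. The operator $R$ has norm
at most $1/(2\kappa)$ on every $L^p$. We have
$\log\abs a=\Re\int q\gamma_-\dd x$ and
$\gamma_-=R(\overline q-q\gamma_-^2)$. Also $\abs{\gamma_-}\leq R\abs q$ by
\eqref{eq:weyl-small}. H\"older's inequality bounds $\int qR(q\gamma_-^2)$ by
$\norm q_4^4/(8\kappa^3)$. The Poisson formula and Plancherel's theorem
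therefore give
\[
 \Bigl|\frac2\pi\int\frac{\kappa^2\nu}{\kappa^2+\lambda^2}\dd\lambda
 -\int\frac{4\kappa^2\abs{\widehat q}^2}{4\kappa^2+\xi^2}\dd\xi\Bigr|
 \leq\frac{\norm q_4^4}{4\kappa^2},
\]
where the first term equals $2\kappa\log\abs{a(i\kappa)}$. Letting
$\kappa\to\infty$ proves the first identity in \eqref{eq:trace}. Subtracting
it and multiplying by $4\kappa^2$ proves the assertions about $\cE_\kappa$.
Since $\nu\in L^1$ and $a\to1$ at infinity, the boundary argument of $a$ is
$\cH\nu$.
\end{proof}

The scattering data of non-integrable potentials are studied in
\cite{SW1998,Den2006}. We include a short proof of what we need.

\begin{lemma}\label{lem:extension}
Let $q_n\in H^1\cap L^1$ converge to $q$ in $H^1$. Then $T[q_n]$ converges in
measure and $\nu[q_n]$ converges in $L^1$. The limits depend only on $q$, and
we denote them by $T[q]$ and $\nu[q]$. They satisfy $a=e^{\nu+i\cH\nu}$,
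$\abs a^2-\abs b^2=1$, and \eqref{eq:trace}.
\end{lemma}

\begin{proof}
Let $q_n^l$, $q_n^c$, $q_n^r$ be the restrictions of $q_n$ to $x<-R$,
$\abs x\leq R$, and $x>R$. Then $T[q_n]=T[q_n^r]T[q_n^c]T[q_n^l]$. By
\eqref{eq:trace}, $\nu[q_n^l]$ and $\nu[q_n^r]$ tend to zero in $L^1$ as
$R\to\infty$, uniformly in $n$. Since $\cH$ is of weak type $(1,1)$, the two
outer factors tend to $I$ in measure, uniformly in $n$. The middle factor
converges uniformly as $n\to\infty$ for fixed $R$. By \eqref{eq:trace}, its
norm exceeds $K$ only on a set of measure $O(1/\log K)$, uniformly in $n$ and
$R$. Hence $T[q_n]$ is Cauchy in measure.

The factorization also gives
$\nu[q_n]\leq\log4+\norm{q_n^c}_1+\nu[q_n^l]+\nu[q_n^r]$, so the functions
$\nu[q_n]$ are uniformly integrable. Letting $\kappa\to\infty$ in
\eqref{eq:trace} bounds their second moments. Vitali's theorem gives
convergence in $L^1$, and the remaining assertions follow.
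\end{proof}

\subsection{The variation of the scattering data}

Suppose that $q(t,x)$ is smooth in $x$, is $C^1$ in $t$, and solves
$i\partial_tq+\partial_x^2q=2\abs q^2q+F$. Put
\[
 \sP=\begin{pmatrix}-2iz^2-i\abs q^2&2zq+iq_x\\
 2z\overline q-i\overline q_x&2iz^2+i\abs q^2\end{pmatrix},
 \qquad
 \mathsf F=\begin{pmatrix}0&-iF\\i\overline F&0\end{pmatrix}.
\]
A direct computation gives $\sL_t-\sP_x+[\sL,\sP]=\mathsf F$. Variation of
constants then yields
\begin{equation}\label{eq:curvature}
 \partial_tY(x,x_0)=\sP(x)Y(x,x_0)-Y(x,x_0)\sP(x_0)
 +\int_{x_0}^xY(x,x')\mathsf F(x')Y(x',x_0)\dd x'.
\end{equation}

Let $\psi,\widetilde\psi$ solve \eqref{eq:ZS} with potential $u$, and let
$\vartheta\in W^{1,1}$ be real. When the products below are bounded, define
\begin{equation}\label{eq:B-def}
 \cB_\vartheta(\psi,\widetilde\psi)
 :=i\int\vartheta\bigl(\overline u\psi_1\widetilde\psi_1
 +u\psi_2\widetilde\psi_2\bigr)\dd x
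 =-\frac i2\int\vartheta'\bigl(\psi_1\widetilde\psi_2
 +\psi_2\widetilde\psi_1\bigr)\dd x.
\end{equation}
The second expression follows from \eqref{eq:ZS} by integration by parts. If
$u$ is a solution of \eqref{eq:forced} in $\Sigma$, then
\begin{equation}\label{eq:ab-evolution}
 \partial_ta=-\cB_V(\psi^-,\psi^+),\qquad
 \partial_tb-4i\lambda^2b=\cB_V(\psi^-,\psi^{+*}).
\end{equation}
These are the formulas of \cite{KN1978}. To derive them, apply
\eqref{eq:curvature} to a spatial mollification of $u$, and use that
$e^{i\lambda x\sigma_3}Y(x,x_0)e^{-i\lambda x_0\sigma_3}\to T$ as
$x\to+\infty$ and $x_0\to-\infty$. The mollified functions and their forcing
terms converge to $u$ and $Vu$ in $C_tL^1_x$, so the time-integrated
identities pass to the limit. The first formula extends to $z\in\C_+$ by
analyticity.

The next lemma is the central estimate. Its constant does not depend on the
potential outside $J$.

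\begin{lemma}\label{lem:key}
Let $u\in L^1\cap L^\infty$, let $J$ be a compact interval with
$\abs J\int_J\abs u^2\leq1$, and let $\vartheta\in W^{1,1}$ be real and
supported in $J$. There is an absolute constant $C$ such that, for
$\psi,\widetilde\psi\in\{\psi^-,\psi^+\}$,
\[
 \int_\R\frac{\abs{\cB_\vartheta(\psi,\widetilde\psi)}}{\abs a^2}\dd\lambda
 \leq C[\vartheta]_J.
\]
\end{lemma}

\begin{proof}
Translate so that $J=[0,L]$. Note that $\int_J\abs u\leq1$ and
$\norm\vartheta_\infty\leq\norm{\vartheta'}_1$. Let $Y^1=(\alpha_1,\alpha_2)$
and $Y^2$ be the columns of $Y(x,0;z)$, and set
$B_{kl}(z)=\cB_\vartheta(Y^k,Y^l)$. For $x\in J$ we have
$\abs{Y(x,0;z)}\leq e^{1+L\abs\eta}$, so $B_{kl}$ is entire of exponential
type at most $2L$. Expanding $\psi$ and $\widetilde\psi$ in the basis
$Y^1,Y^2$ gives
\begin{equation}\label{eq:key-factor}
 \abs a^{-2}\abs{\cB_\vartheta(\psi,\widetilde\psi)}
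 \leq\varpi(0,\lambda)\sum_{k,l}\abs{B_{kl}(\lambda)}.
\end{equation}

We claim that $\norm{B_{kl}}_1\lesssim[\vartheta]_J$. For real $\lambda$ we
have $Y^2=Y^{1*}$, and hence $\abs{B_{22}}=\abs{B_{11}}$. Also
$1+\abs{\alpha_2}^2=\abs{\alpha_1}^2=e^{2\nu[u\mathbf 1_{[0,x]}]}\leq e^2$.
Thus \eqref{eq:trace} gives
\begin{equation}\label{eq:alpha-two}
 \int\abs{\alpha_2(x,\lambda)}^2\dd\lambda\lesssim L^{-1},\qquad x\in J.
\end{equation}
The second expression in \eqref{eq:B-def} gives
$B_{12}=B_{21}=-i\int\vartheta'\abs{\alpha_2}^2\dd x$, and the claim follows
for these entries. The first expression gives
\[
 -iB_{11}=\int_J\vartheta\overline u\alpha_1^2\dd x
 +\int_J\vartheta u\alpha_2^2\dd x.
\]
The second term has $L^1_\lambda$ norm $O(L^{-1}\norm\vartheta_\infty)$ by
\eqref{eq:alpha-two}. For the first, put
$\Xi(x,\lambda)=\int_x^L\vartheta\overline ue^{-2i\lambda x'}\dd x'$. Since
$(e^{2i\lambda x}\alpha_1^2)'=2e^{2i\lambda x}u\alpha_1\alpha_2$, integration
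by parts gives
\[
 \int_J\vartheta\overline u\alpha_1^2\dd x
 =\Xi(0,\lambda)+2\int_J\Xi(x,\lambda)e^{2i\lambda x}u\alpha_1\alpha_2\dd x.
\]
Here $\norm{\Xi(0,\cdot)}_1$ is a constant multiple of
$\norm{\widehat{\vartheta u}}_1$, and
$\norm{\Xi(x,\cdot)}_2\lesssim L^{-1/2}\norm\vartheta_\infty$ by Plancherel's
theorem. Cauchy--Schwarz in $\lambda$ and \eqref{eq:alpha-two} bound the last
integral in $L^1_\lambda$ by $CL^{-1}\norm\vartheta_\infty$. The claim is
proved.

Divide $\R$ into intervals $I$ of length $1/L$. Estimate
\eqref{eq:density-bound} with $\eta=1/L$ gives
$\int_I\varpi(0,\lambda)\dd\lambda\lesssim1/L$ for each $I$. Therefore
\[
 \int\varpi(0,\lambda)\abs{B_{kl}}\dd\lambda
 \lesssim L^{-1}\sum_I\sup_I\abs{B_{kl}}
 \leq\norm{B_{kl}}_1+L^{-1}\norm{B_{kl}'}_1\leq3\norm{B_{kl}}_1.
\]
The last step is Bernstein's inequality for functions of exponential type
$2L$. In view of \eqref{eq:key-factor}, this proves the lemma.
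\end{proof}

For a solution $u$, write $a(t)$, $b(t)$, $\nu(t)$, $\cE_\kappa(t)$ for the
data of $u(t)$, and put
\[
 r(t,\lambda)=e^{-4i\lambda^2t}\,\frac{b(t,\lambda)}{a(t,\lambda)}.
\]

\begin{proposition}\label{prop:variation}
Let $u\in C([t_1,t_2];H^1)$ solve \eqref{eq:forced}, and let
$\kappa\geq1+\sup_t\norm{u(t)}_\infty$. Then
\begin{align}
 \norm{r(t_2)-r(t_1)}_1+\norm{\cH\nu(t_2)-\cH\nu(t_1)}_1
 &\lesssim\int_{t_1}^{t_2}\cD\dd t,\label{eq:variation}\\
 \abs{\cE_\kappa(t_2)-\cE_\kappa(t_1)}
 &\lesssim\int_{t_1}^{t_2}\cD_0\dd t.\label{eq:energy-variation}
\end{align}
The constants are independent of $t_1$, $t_2$, and $\kappa$.
\end{proposition}

\begin{proof}
By continuous dependence, $u$ is a limit in $C([t_1,t_2];H^1)$ of solutions in
$\Sigma$. By Lemma~\ref{lem:extension} and Fatou's lemma, it suffices to treat
such solutions.

Write $\cB_{--}$, $\cB_{-+}$, $\cB_{++}$ for the values of $\cB_V$ on the pairs
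of Jost solutions. For real $\lambda$ we have
$\overline{\cB_V(\psi,\widetilde\psi)}=-\cB_V(\psi^*,\widetilde\psi^*)$.
Combining \eqref{eq:ab-evolution} with \eqref{eq:jump}, we obtain
\[
 \partial_tr=e^{-4i\lambda^2t}\frac{\cB_{--}}{a^2},\qquad
 2i\,\partial_t\cH\nu=\frac{a_t}a-\frac{\overline a_t}{\overline a}
 =-\frac{2\cB_{-+}+\overline b\,\cB_{--}-b\,\cB_{++}}{a^2\,\overline a}.
\]
Both $1/\abs a$ and $\abs b/\abs a$ are at most one. Since
$\cB_V=\sum_k\cB_{\chi_kV}$, Lemmas~\ref{lem:decomposition} and \ref{lem:key}
bound the two derivatives in $L^1_\lambda$ by $C\cD$. This proves
\eqref{eq:variation}.

Now let $z=i\kappa$ and $w=\gamma_+\gamma_-$. By \eqref{eq:ab-evolution} and
\eqref{eq:B-def}, $\partial_t\log a=i\int V_x\,w(1-w)^{-1}\dd x$.
Lemma~\ref{lem:trace} and conservation of mass give
\[
 \partial_t\cE_\kappa=8\kappa^3\int V_x\frac{\Im w}{\abs{1-w}^2}\dd x.
\]
By \eqref{eq:weyl-small}, $\abs{\gamma_\pm}\leq\norm u_\infty/(2\kappa)\leq
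\frac12$. With $R=(2\kappa+\partial_x)^{-1}$,
\[
 2\kappa\gamma_--\overline u=-R\overline u_x-2\kappa R(u\gamma_-^2),
\]
so $\norm{2\kappa\gamma_--\overline u}_2\lesssim\kappa^{-1}$. By reflection,
$\norm{2\kappa\gamma_++u}_2\lesssim\kappa^{-1}$. Since
\[
 4\kappa^2w+\abs u^2
 =2\kappa\gamma_+(2\kappa\gamma_--\overline u)+\overline u(2\kappa\gamma_++u),
\]
we conclude that $\kappa^3\norm{\Im w}_2\lesssim\norm u_\infty$. Moreover,
$\norm{V_x}_2\lesssim\norm u_\infty^2\norm{\rho_x}_2+\norm u_\infty^4$. By
\eqref{eq:sup-bounds},
\[
 \abs{\partial_t\cE_\kappa}
 \lesssim\norm u_\infty^3\norm{\rho_x}_2+\norm u_\infty^5\lesssim\cD_0,
\]
which proves \eqref{eq:energy-variation}.
\end{proof}

\subsection{The limiting data}

Convergence of $r$ alone would allow
$\nu=-\frac12\log(1-\abs r^2)$ to develop a singular part. The second term in
\eqref{eq:variation} excludes this. We use two classical facts; see
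\cite{G2007}. For $f,g\in L^1$, one has $g=\cH f$ almost everywhere if and
only if $\widehat g=-i\sgn(\cdot)\widehat f$. A finite complex measure whose
Fourier transform vanishes on a half-line is absolutely continuous (F.~and
M.~Riesz).

\begin{theorem}\label{thm:data}
Let $u$ be a dispersive solution of \eqref{eq:forced}. As $t\to\infty$, the
function $\nu(t)$ converges in $L^1$ to some $\nu_\infty\geq0$, and
\[
 a(t)\longrightarrow a_\infty,\qquad
 e^{-4i\lambda^2t}b(t)\longrightarrow b_\infty
\]
locally in measure, with $\log\abs{a_\infty}=\nu_\infty$. The function
\begin{equation}\label{eq:A-def}
 A(\xi):=\bigl(\pi^{-1}\nu_\infty(-\xi/2)\bigr)^{1/2}
\end{equation}
satisfies
\begin{equation}\label{eq:A-identities}
 \norm A_2^2=M,\qquad
 \norm{\xi A}_2^2=\lim_{t\to\infty}\norm{u_x(t)}_2^2=E.
\end{equation}
\end{theorem}

\begin{proof}
Put $f_t=\nu(t)-\nu(0)$. These functions are bounded in $L^1$. By
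Propositions~\ref{prop:adapted} and \ref{prop:variation}, $\cH f_t$ belongs to
$L^1$ and converges in $L^1$ to some $g$. Hence $\widehat f_t$ converges
uniformly to $i\sgn(\cdot)\widehat g$. It follows that $f_t$ converges
weak-$*$ to a finite measure $f$ with $\widehat f=i\sgn(\cdot)\widehat g$. The
Fourier transform of $f+ig$ vanishes on $(-\infty,0)$, so $f\in L^1$.
Continuity of $\widehat f$ and $\widehat g$ at zero forces $\int f=0$.

Now $f_t-f=-\cH(\cH f_t-g)$ tends to zero in measure, by the weak $(1,1)$
bound. Thus the nonnegative functions $\nu(t)$ converge in measure to
$\nu_\infty=\nu(0)+f$, and all of them have the same integral as
$\nu_\infty$. Scheff\'e's lemma gives convergence in $L^1$. Consequently
$a(t)=e^{\nu(t)+i\cH\nu(t)}$ converges locally in measure. By
\eqref{eq:variation}, so does $e^{-4i\lambda^2t}b(t)=r(t)a(t)$.

The first identity in \eqref{eq:A-identities} follows from \eqref{eq:trace}.
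For the second, let $t_2\to\infty$ and then $\kappa\to\infty$ in
\eqref{eq:energy-variation}. Since
$\frac8\pi\int\lambda^2\nu_\infty=\norm{\xi A}_2^2$, estimate \eqref{eq:trace}
gives
\[
 \Bigl|\norm{\xi A}_2^2-\norm{u_x(t)}_2^2\Bigr|
 \leq\norm{u(t)}_4^4+C\int_t^\infty\cD_0\dd t'\longrightarrow0.
\]
Finally, $\bigl|E-\norm{u_x(t)}_2^2\bigr|\lesssim\norm{u(t)}_\infty^2\to0$.
\end{proof}

\section{Rigidity of self-similar scattering data}\label{sec:rigidity}

This section identifies local weak limits of potentials from the limit of
their scattering data. No global bound on the potentials is assumed. The use
of a harmonic majorant to obtain weak compactness in a Hardy space also appears
in \cite{C2026}. The passage from a constant jump to a differential equation
in $z$ goes back to Its \cite{I1981} and Deift and Zhou \cite{DZ1993}. The
resulting relation between $c$ and $a_0$ is the Landau--Zener formula.

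\begin{proposition}\label{prop:rigidity}
Let $q_n\in H^1(\R)$ converge weakly in $L^2(-1,1)$ to $q$. Suppose that, for
some constants $a_0,b_0\in\C$,
\[
 a[q_n](\lambda)\longrightarrow a_0,\qquad
 b[q_n](\lambda)\longrightarrow b_0e^{4i\lambda^2}
\]
locally in measure. Then there is $c\in\C$ such that
\[
 q(y)=ce^{iy^2/4}\quad\text{on }(-1,1),\qquad
 \abs c^2=\frac1{2\pi}\log\abs{a_0}.
\]
\end{proposition}

\begin{proof}
Note that $\abs{a_0}^2-\abs{b_0}^2=1$. By Lemma~\ref{lem:extension}, we may
multiply each $q_n$ by a smooth cutoff that equals one on a large interval. We
therefore assume $q_n\in H^1\cap L^1$.

\smallskip
\emph{Step 1: an entire limit.}
For $\abs y<1$, form the matrix
\[
 X_n(y,z)=a[q_n]^{-1}\bigl(e^{izy}\psi_n^-,\,e^{-izy}\psi_n^+\bigr),
 \qquad \det X_n=a[q_n]^{-1}.
\]
Each such $y$ is an endpoint of a unit interval contained in $[-1,1]$. By
\eqref{eq:density-bound} at $z=i$, the sequence $(z+i)^{-1}X_n(y,\cdot)$ is
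bounded in $\mathbb H^2$. Pass to a subsequence that converges weakly for
$y=0$. For fixed $z$, the fundamental matrices $Y_n(\cdot,0;z)$ are bounded in
$H^1(-1,1)$, so they converge uniformly to the fundamental matrix of $q$.
Hence, for every $y$, the sequence $(z+i)^{-1}X_n(y,\cdot)$ converges
pointwise in $\C_+$ and weakly in $\mathbb H^2$. Call the limit
$(z+i)^{-1}X(y,\cdot)$. The functions $1/a[q_n]$ are bounded by one, and the
Poisson formula shows that they converge to $1/a_0$ in $\C_+$. Thus
$\det X=1/a_0$. Set
\[
 \Phi(y,z)=X(y,z)e^{-i(zy+2z^2)\sigma_3}.
\]
Its columns solve \eqref{eq:ZS} in $y$ with potential $q$.

On the real axis, \eqref{eq:jump} says that
$\Psi_n=X_ne^{-i\lambda y\sigma_3}$ satisfies
\[
 \sigma_1\overline{\Psi_n}
 =\Psi_n\,\frac1{\overline a}\begin{pmatrix}\overline b&1\\1&-b\end{pmatrix},
 \qquad a=a[q_n],\quad b=b[q_n].
\]
The matrix multiplying $\Psi_n$ is unitary and converges locally in measure.
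The relation therefore passes to the weak limit and gives
\begin{equation}\label{eq:constant-jump}
 \sigma_1\overline{\Phi(y,\lambda)}=\Phi(y,\lambda)C_0,\qquad
 C_0=\frac1{\overline{a_0}}
 \begin{pmatrix}\overline{b_0}&1\\1&-b_0\end{pmatrix}.
\end{equation}
The boundary values are attained in $L^2_{\mathrm{loc}}$. By Morera's theorem,
the formula $\Phi(y,z)=\sigma_1\overline{\Phi(y,\overline z)}C_0^{-1}$ extends
$\Phi(y,\cdot)$ to an entire function with determinant $1/a_0$.

\smallskip
\emph{Step 2: the shape of $q$.}
The function $\cS=(\partial_z\Phi)\Phi^{-1}$ is entire, and
$\cS(y,z)=\sigma_1\overline{\cS(y,\overline z)}\sigma_1$. In $\C_+$,
\[
 \cS=(\partial_zX)X^{-1}-i(y+4z)X\sigma_3X^{-1}.
\]
The $\mathbb H^2$ bound and Cauchy's estimate give
\begin{equation}\label{eq:X-growth}
 \abs X\leq C\abs{z+i}\eta^{-1/2},\qquad
 \abs{\partial_zX}\leq C\abs{z+i}\eta^{-3/2}.
\end{equation}
Hence $\abs\cS\leq C(1+\abs z)^4\abs{\Im z}^{-2}$ in both half-planes. On the
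circle $\abs z=R$ we have $\abs{z^2-R^2}=2R\abs{\Im z}$. The maximum principle
for $(z^2-R^2)^2\cS$ gives $\abs\cS\leq CR^2$ for $\abs z\leq R/2$ and
$R\geq1$. So $\cS$ is a polynomial in $z$.

We identify it by letting $z=i\eta\to i\infty$. Every $\mathbb H^2$ function
is $o(\eta^{-1/2})$ on $\{\Im z\geq\eta\}$. Hence $X=o(\eta^{1/2})$,
$\partial_zX=o(\eta^{-1/2})$, and $(\partial_zX)X^{-1}=o(1)$. In the limit we
retain $\abs{X_{21}}\leq\abs{X_{11}}$ and $\abs{X_{12}}\leq\abs{X_{22}}$.
Since $\det X\neq0$, the ratios $\gamma_-=X_{21}/X_{11}$ and
$\gamma_+=X_{12}/X_{22}$ are defined, are bounded by one, and solve their
Riccati equations on $(-1,1)$. As $q\in L^2$, estimate \eqref{eq:weyl-small}
gives $\gamma_\pm(y,i\eta)=o(\eta^{-1/2})$. Now
\[
 X\sigma_3X^{-1}=\frac1{1-\gamma_+\gamma_-}
 \begin{pmatrix}1+\gamma_+\gamma_-&-2\gamma_+\\
 2\gamma_-&-1-\gamma_+\gamma_-\end{pmatrix}.
\]
Thus the polynomial $\cS+i(y+4z)\sigma_3$ has diagonal entries $o(1)$ and
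off-diagonal entries $o(\eta^{1/2})$. We conclude that
\[
 \cS(y,z)=-i(y+4z)\sigma_3+S(y)
\]
with $S(y)$ off-diagonal. Since $\Phi_y=\sL\Phi$, the function $\cS$ is
absolutely continuous in $y$ and $\cS_y=-i\sigma_3+[\sL,\cS]$. This reads
\[
 S'=iz[\sigma_3,4Q-S]+iy[\sigma_3,Q]+[Q,S].
\]
The coefficient of $z$ gives $S=4Q$. The remaining terms give $q'=iyq/2$, so
$q=ce^{iy^2/4}$.

\smallskip
\emph{Step 3: the modulus of $c$.}
At $y=0$, the equation $\partial_z\Phi=\cS\Phi$ shows that the first column
$(f,g)$ of $X$ solves
\begin{equation}\label{eq:weber}
 f'=4cg,\qquad g'=8izg+4\overline cf.
\end{equation}
The second column $(f_+,g_+)$ solves $f_+'=-8izf_++4cg_+$ and
$g_+'=4\overline cf_+$. Hence
\[
 \bigl(\overline{g_+(-\overline z)},\,-\overline{f_+(-\overline z)}\bigr)
\]
also solves \eqref{eq:weber}. A third solution is
$(f_0,g_0)=\bigl(\frac14(G'-8izG),\overline cG\bigr)$, where
\[
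 G(z)=\int_0^\infty s^{-2i\abs c^2}\exp\bigl(-s^2+4e^{i\pi/4}zs\bigr)\dd s.
\]
Indeed, integration by parts gives $(G'-8izG)'=16\abs c^2G$. On the ray
$\arg z=3\pi/4$ all three solutions grow at most polynomially, by
\eqref{eq:X-growth} and the formula for $G$. The Wronskian of any two of them
is a constant multiple of $e^{4iz^2}$, which equals $e^{4\abs z^2}$ on that
ray. So the three solutions are proportional.

At $z=0$ the columns of $\Phi(0,\cdot)$ are therefore nonzero multiples of
$(1,\gamma_0)$ and $(-\overline{\gamma_0},1)$, where
\[
 \gamma_0=\frac{g_0(0)}{f_0(0)}
 =\overline c\,e^{-i\pi/4}\,
 \frac{\Gamma_{\mathrm E}(\frac12-i\abs c^2)}{\Gamma_{\mathrm E}(1-i\abs c^2)}
\]
and $\Gamma_{\mathrm E}$ is Euler's gamma function. The identities
$\abs{\Gamma_{\mathrm E}(\frac12+is)}^2=\pi/\cosh\pi s$ and
$\abs{\Gamma_{\mathrm E}(1+is)}^2=\pi s/\sinh\pi s$ give
$\abs{\gamma_0}^2=\tanh(\pi\abs c^2)$.

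Denote the two columns by $\Phi^-$ and $\Phi^+$. By continuity,
\eqref{eq:constant-jump} holds at $\lambda=0$, and its second column says that
$\Phi^-=\overline{a_0}\Phi^{+*}+b_0\Phi^+$. Hence
\[
 \frac{\abs{b_0}}{\abs{a_0}}
 =\frac{\abs{\det(\Phi^{+*},\Phi^-)}}{\abs{\det(\Phi^-,\Phi^+)}}
 =\frac{2\abs{\gamma_0}}{1+\abs{\gamma_0}^2}.
\]
Since $\abs{a_0}^2-\abs{b_0}^2=1$, we obtain
$\abs{a_0}=(1+\abs{\gamma_0}^2)/(1-\abs{\gamma_0}^2)=e^{2\pi\abs c^2}$.
\end{proof}

\section{Modified scattering in the energy space}\label{sec:scattering}

In the first two subsections, $u$ is a dispersive solution of
\eqref{eq:forced} and $A$ is given by \eqref{eq:A-def}. Define the
self-similar profile $U$ by
\[
 u(t,x)=(2it)^{-1/2}e^{ix^2/(4t)}U\Bigl(t,\frac x{2t}\Bigr).
\]
With $u^\flat(t)=e^{-it\partial_x^2}u(t)$, the formula for the free kernel
gives
\begin{equation}\label{eq:fresnel}
 U(t)=\cF\bigl[e^{ix^2/(4t)}u^\flat(t)\bigr].
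\end{equation}
The magnification of $u$ around the ray $x=2t\xi$ is
\begin{equation}\label{eq:zoom}
\begin{aligned}
 q_{t,\xi}(s,y)
 &:=\sqrt t\,e^{-i\xi\sqrt t\,y-its\xi^2}u\bigl(ts,2ts\xi+\sqrt t\,y\bigr)\\
 &\phantom{:}=(2is)^{-1/2}e^{iy^2/(4s)}
 U\Bigl(ts,\xi+\frac y{2s\sqrt t}\Bigr).
\end{aligned}
\end{equation}
It is obtained from $u$ by a Galilean boost and the scaling of
\eqref{eq:cubic}.

\subsection{Convergence of the amplitude}

\begin{proposition}\label{prop:amplitude}
As $t\to\infty$,
\[
 \bigl\|\abs{U(t)}-A\bigr\|_2+\norm{U(t)-e^{it\xi^2}\widehat u(t)}_2
 +\sup_{\abs h\leq t^{-1/2}}\norm{U(t,\cdot+h)-U(t)}_2\longrightarrow0.
\]
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence of any given sequence
$t_n\to\infty$. Write $q_{n,\xi}=q_{t_n,\xi}(1,\cdot)$.

Let $q(y)=Le^{-i\xi Ly-i\theta}u(x_0+Ly)$. If $\psi$ solves \eqref{eq:ZS} for
$u$ at $\lambda$, then $e^{-\frac i2(\xi Ly+\theta)\sigma_3}\psi(x_0+Ly)$
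solves it for $q$ at $\zeta=L(\lambda+\xi/2)$. Hence $a[q](\zeta)=a[u](\lambda)$
and $b[q](\zeta)=e^{i\theta+2i\lambda x_0}b[u](\lambda)$. These formulas
extend to $H^1$ by Lemma~\ref{lem:extension}. With
$\lambda=-\xi/2+\zeta/\sqrt{t_n}$, they give
\[
 a[q_{n,\xi}](\zeta)=a(t_n,\lambda),\qquad
 b[q_{n,\xi}](\zeta)=e^{4i\zeta^2}e^{-4i\lambda^2t_n}b(t_n,\lambda).
\]
Translation is continuous for local convergence in measure. By
Theorem~\ref{thm:data}, these two functions converge to $a_\infty(-\xi/2)$ and
$e^{4i\zeta^2}b_\infty(-\xi/2)$ locally in measure in $(\xi,\zeta)$. Along a
subsequence they converge almost everywhere. By Fubini's theorem, the
hypothesis on the scattering data in Proposition~\ref{prop:rigidity} then
holds for almost every $\xi$.

Define the local mass and a packet coefficient, in the spirit of
\cite{IT2015}, by
\begin{align*}
 e_n(\xi)&=\frac12\int_{-1}^1\Bigl|U\Bigl(t_n,\xi+\frac y{2\sqrt{t_n}}\Bigr)\Bigr|^2\dd y
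 =\int_{-1}^1\abs{q_{n,\xi}}^2\dd y,\\
 \Gamma_n(\xi)&=\frac12\int_{-1}^1U\Bigl(t_n,\xi+\frac y{2\sqrt{t_n}}\Bigr)\dd y
 =\frac{(2i)^{1/2}}2\int_{-1}^1e^{-iy^2/4}q_{n,\xi}\dd y.
\end{align*}
Then $\abs{\Gamma_n}^2\leq e_n$ and $\int e_n=M$. In
Proposition~\ref{prop:rigidity} we have $\abs c^2=A(\xi)^2/2$. By weak
compactness, the following holds for almost every $\xi$: along any subsequence
on which $e_n(\xi)$ is bounded, $\abs{\Gamma_n(\xi)}\to A(\xi)$.

In particular, $\liminf e_n\geq A^2$ almost everywhere. Since
$\int e_n=\int A^2$ by \eqref{eq:A-identities}, dominated convergence gives
$\norm{e_n-A^2}_1=2\int(A^2-e_n)_+\to0$. Along a further subsequence,
$e_n\to A^2$ almost everywhere, and therefore $\abs{\Gamma_n}\to A$ almost
everywhere. As $\abs{\Gamma_n}^2\leq e_n$, it follows that
$\abs{\Gamma_n}\to A$ in $L^2$.

By \eqref{eq:fresnel},
\[
 \Gamma_n=\cF\Bigl[\frac{\sin(x/(2\sqrt{t_n}))}{x/(2\sqrt{t_n})}\,
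 e^{ix^2/(4t_n)}u^\flat(t_n)\Bigr].
\]
We have shown that $\norm{\Gamma_n}_2^2\to M=\norm{u^\flat(t_n)}_2^2$. The
multiplier has modulus at most one, and its modulus is bounded away from one
for $\abs x\geq\delta\sqrt{t_n}$. Consequently,
\[
 \int_{\abs x\geq\delta\sqrt{t_n}}\abs{u^\flat(t_n,x)}^2\dd x\longrightarrow0
 \qquad\text{for every }\delta>0.
\]
By \eqref{eq:fresnel}, the last two terms in the proposition tend to zero, and
$\norm{U(t_n)-\Gamma_n}_2\to0$. This also gives $\abs{U(t_n)}\to A$ in $L^2$.
\end{proof}

\subsection{The logarithmic phase}

Fix $A_0>0$. The function
\[
 q_*(s,y)=(2is)^{-1/2}A_0e^{iy^2/(4s)-iA_0^2\log s}
\]
solves $i\partial_sq+\partial_y^2q=2\abs q^2q$. For $s\in[1,3]$ and
$q\in L^2(-1,1)$, put
\[
 d(s,q)=\min_{\abs Z=1}\norm{q-Zq_*(s)}_{L^2(-1,1)}.
\]
We want to show that a solution which stays close to the circle of functions
$Zq_*$ cannot drift along it. Closeness in $L^2$ does not control the cubic
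term. We use instead the matrix $\sP$, which is only quadratic in $q$.

\begin{lemma}\label{lem:phase}
There is a continuous map $P:[1,3]\times L^2(-1,1)\to\C$, with
$P(s,Zq_*(s))=\overline Z$ for $\abs Z=1$, that has the following property.
Suppose that $q\in C([1,3];H^1)$ solves
$i\partial_sq+\partial_y^2q=2\abs q^2q+F$ with $F\in C([1,3];L^2)$. Then, for
every $\varepsilon>0$ and $s_1\in[1,3]$,
\begin{align*}
 \abs{P(s_1,q(s_1))-P(1,q(1))}
 \leq2\varepsilon&+C_\varepsilon\int_1^3d(s,q(s))^2\dd s\\
 &+C\int_1^3\!\!\int_{-1}^1\abs F\bigl(1+\cM(q\mathbf 1_{[-1,1]})\bigr)\dd y\dd s.
\end{align*}
Here $C$ depends only on $A_0$, and $C_\varepsilon$ only on $A_0$ and
$\varepsilon$.
\end{lemma}

\begin{proof}
Let $Y=Y(y,y_0;i)$ on the triangle $\Delta=\{-1<y_0<y<1\}$. By
\eqref{eq:flux}, $\abs{Y_{11}}^2-\abs{Y_{21}}^2$ increases with $y$ from the
value one. Since $\partial_{y_0}Y=-Y\sL(y_0)$, the quantity
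$\abs{Y_{11}}^2-\abs{Y_{12}}^2$ likewise increases from one as $y_0$
decreases. Hence
\[
 \gamma=Y_{21}/Y_{11},\qquad \widetilde\gamma=Y_{12}/Y_{11},\qquad
 \delta=Y_{11}^{-2}
\]
are bounded by one. They depend continuously on $q\in L^2(-1,1)$ in the
uniform norm, and
\begin{equation}\label{eq:gamma-delta}
 \partial_y\gamma=\overline q(y)-2\gamma-q(y)\gamma^2,\qquad
 \partial_{y_0}\delta=2\delta\bigl(1+\overline q(y_0)\widetilde\gamma\bigr).
\end{equation}
For smooth $q$, identity \eqref{eq:curvature} and $\det Y=1$ give
\begin{equation}\label{eq:gamma-time}
 \partial_s\gamma=\sP_{21}(y)-2\sP_{11}(y)\gamma-\sP_{12}(y)\gamma^2
 -\sP_{21}(y_0)\delta+\mathcal R,
\end{equation}
where
\[
 \mathcal R=i\delta(y,y_0)\int_{y_0}^y
 \bigl[\overline F(y')Y_{11}(y',y_0)^2+F(y')Y_{21}(y',y_0)^2\bigr]\dd y'.
\]
By monotonicity,
$\abs{Y_{11}(y',y_0)}^2(1-\abs{\gamma(y',y_0)}^2)\leq\abs{Y_{11}(y,y_0)}^2$.
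Extend $\gamma(\cdot,y_0)$ and $q$ by zero to the left of $y_0$, and apply
\eqref{eq:weyl-gap} with $\eta=1$ and
$h^{-1}=1+\cM(q\mathbf 1_{[-1,1]})(y')$. We obtain
\begin{equation}\label{eq:R-bound}
 \abs{\mathcal R}\leq\int_{y_0}^y\abs F\frac{1+\abs\gamma}{1-\abs\gamma}\dd y'
 \leq e^3\int_{-1}^1\abs F\bigl(1+\cM(q\mathbf 1_{[-1,1]})\bigr)\dd y'.
\end{equation}

Let $\gamma_*(s,y,y_0)$ be the smooth function $\gamma$ associated with
$q_*(s)$. By \eqref{eq:gamma-delta}, it does not vanish on any open subset of
$\Delta$. Fix a nonzero $\chi\geq0$ in $C_c^\infty(\Delta)$ and set
\[
 \phi=\frac{\chi\overline{\gamma_*}}{\iint_\Delta\chi\abs{\gamma_*}^2},
 \qquad P(s,q)=\iint_\Delta\phi\gamma\dd y\dd y_0.
\]
Multiply \eqref{eq:gamma-time} by $\phi$ and integrate over $\Delta$.
Integrate by parts in the three terms that contain a derivative of $q$, using
\eqref{eq:gamma-delta}. The result has the form
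\begin{equation}\label{eq:P-derivative}
 \frac{\dd}{\dd s}P(s,q(s))=\Lambda(s,q(s))+\iint_\Delta\phi\mathcal R\dd y\dd y_0.
\end{equation}
Here $\Lambda$ is a finite sum of integrals over $\Delta$. Each integrand is a
product of a fixed smooth function, a monomial in
$\gamma,\widetilde\gamma,\delta$, and at most two factors $q$ or $\overline q$
evaluated at $y$ or $y_0$. Therefore $\Lambda$ is continuous on
$[1,3]\times L^2(-1,1)$, and
$\abs{\Lambda(s,q)}\leq C(1+\norm q_{L^2(-1,1)}^2)$. Mollification in $y$
extends the integrated form of \eqref{eq:P-derivative} to the solutions in the
lemma.

Replacing $q$ by $Zq$ with $\abs Z=1$ replaces
$(\gamma,\widetilde\gamma,\delta)$ by
$(\overline Z\gamma,Z\widetilde\gamma,\delta)$. It thus multiplies $P$ and
$\Lambda$ by $\overline Z$. By construction $P(s,q_*(s))=1$, so
\eqref{eq:P-derivative} with $F=0$ gives $\Lambda(s,q_*(s))=0$. Hence
$\Lambda$ vanishes on the compact set of pairs $(s,Zq_*(s))$. Its continuity
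and quadratic growth imply $\abs\Lambda\leq\varepsilon+C_\varepsilon d^2$. Now
integrate \eqref{eq:P-derivative} and use \eqref{eq:R-bound}.
\end{proof}

Define the unimodular function
\[
 Z(t,\xi)=e^{iA(\xi)^2\log t}\,\frac{U(t,\xi)}{\abs{U(t,\xi)}},
\]
where the quotient is taken to be one if $U(t,\xi)=0$.

\begin{proposition}\label{prop:phase}
As $t\to\infty$,
\[
 \sup_{1\leq s\leq3}\bigl\|A\bigl(Z(ts)-Z(t)\bigr)\bigr\|_2\longrightarrow0.
\]
\end{proposition}

\begin{proof}
Let $t_n\to\infty$ and $s_n\in[1,3]$. It suffices to find a subsequence along
which $Z(t_ns_n,\xi)-Z(t_n,\xi)\to0$ for almost every $\xi$ with $A(\xi)>0$.
Let $q_*^\xi$ be the function $q_*$ with $A_0=A(\xi)$, and set
\[
 Z_n(s,\xi)=e^{-iA(\xi)^2\log t_n}Z(t_ns,\xi),\qquad
 d_n(s,\xi)=\norm{q_{t_n,\xi}(s)-Z_n(s,\xi)q_*^\xi(s)}_{L^2(-1,1)}.
\]
By \eqref{eq:zoom} and Proposition~\ref{prop:amplitude},
\[
 \int d_n(s,\xi)^2\dd\xi
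 =\frac1{2s}\int_{-1}^1\Bigl\|U\Bigl(t_ns,\cdot+\frac y{2s\sqrt{t_n}}\Bigr)
 -A\frac{U(t_ns)}{\abs{U(t_ns)}}\Bigr\|_2^2\dd y\longrightarrow0
\]
uniformly for $s\in[1,3]$.

Since $\abs{Vu}\lesssim\abs u^5$, the function $q_{t,\xi}$ solves the equation
in Lemma~\ref{lem:phase} with $\abs F\lesssim t^{-1}\abs{q_{t,\xi}}^5$. By the
maximal theorem, the last integral in that lemma is
$O(t_n^{-1}+k_n(\xi))$, where
\[
 k_n(\xi)=\frac1{t_n}\int_1^3\!\!\int_{-1}^1\abs{q_{t_n,\xi}}^6\dd y\dd s.
\]
A change of variables and Proposition~\ref{prop:morawetz} give
\[
 \int k_n(\xi)\dd\xi\leq\int_{t_n}^{3t_n}\norm{u(t)}_6^6\dd t\longrightarrow0.
\]
Along a subsequence, the four quantities $d_n(1,\xi)$, $d_n(s_n,\xi)$,
$\int_1^3d_n(s,\xi)^2\dd s$, and $k_n(\xi)$ tend to zero for almost every
$\xi$. Fix such a $\xi$ with $A(\xi)>0$. Lemma~\ref{lem:phase} gives
\[
 P\bigl(s_n,q_{t_n,\xi}(s_n)\bigr)-P\bigl(1,q_{t_n,\xi}(1)\bigr)\longrightarrow0.
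\]
Since $P$ is continuous and the pairs $(s,Zq_*^\xi(s))$ form a compact set,
the two terms are $\overline{Z_n(s_n,\xi)}+o(1)$ and
$\overline{Z_n(1,\xi)}+o(1)$. This is the required convergence.
\end{proof}

\subsection{The main theorem}

We return to a general coefficient $\beta>0$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:assumptions}. Let $u\in C([0,\infty);H^1(\R))$ be a solution
of \eqref{eq:main} that is bounded in $H^1$ and satisfies
$\norm{u(t)}_\infty\to0$ as $t\to\infty$. Then there are a unique function
$A\geq0$ in $L^2(\R)$ and a real measurable function $\omega(t,\xi)$, smooth
in $t\geq1$, such that
\[
 U_\infty(t,\xi):=A(\xi)
 \exp\Bigl(-i\frac\beta2A(\xi)^2\log t+i\omega(t,\xi)\Bigr)
\]
satisfies, as $t\to\infty$,
\begin{align}
 \bigl\|u(t)-e^{it\partial_x^2}\cF^{-1}U_\infty(t)\bigr\|_{H^1}
 &\longrightarrow0,\label{eq:main-fourier}\\
 \Bigl\|u(t,x)-(2it)^{-1/2}e^{ix^2/(4t)}
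 U_\infty\Bigl(t,\frac x{2t}\Bigr)\Bigr\|_{L^2_x}
 &\longrightarrow0,\label{eq:main-physical}\\
 \norm{A\,t\partial_t\omega(t)}_2&\longrightarrow0.\label{eq:main-drift}
\end{align}
In particular, $\norm{A\omega(t)}_2=o(\log t)$. The amplitude satisfies
$\norm A_2^2=M$ and $\norm{\xi A}_2^2=E$.

Conversely, if a solution is bounded in $H^1$ and satisfies
\eqref{eq:main-physical} for some $A\in L^2$ and some real $\omega$, then
$\norm{u(t)}_\infty\to0$.
\end{theorem}

\begin{proof}
The statement is invariant under the normalization made in
Section~\ref{sec:intro}, so let $\beta=2$. Take $A$ from
Theorem~\ref{thm:data}, which gives the identities for $M$ and $E$.

For integers $k\geq0$, choose measurable real functions $\omega_k$ with
$e^{i\omega_k}=Z(e^k)$, $\abs{\omega_0}\leq\pi$, and
$\abs{\omega_{k+1}-\omega_k}\leq\pi$. Then
$\abs{\omega_{k+1}-\omega_k}\leq\frac\pi2\abs{Z(e^{k+1})-Z(e^k)}$, and
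Proposition~\ref{prop:phase} gives $\norm{A(\omega_{k+1}-\omega_k)}_2\to0$.
Let $\varsigma:[0,1]\to[0,1]$ be smooth, equal to zero near $0$ and to one
near $1$. Define
\[
 \omega(t)=\omega_k+\varsigma(\log t-k)(\omega_{k+1}-\omega_k),
 \qquad e^k\leq t\leq e^{k+1}.
\]
Then \eqref{eq:main-drift} holds, and $\norm{A(e^{i\omega(t)}-Z(t))}_2\to0$ by
Proposition~\ref{prop:phase}. Together with Proposition~\ref{prop:amplitude},
this gives
\[
 \norm{U(t)-U_\infty(t)}_2+\norm{e^{it\xi^2}\widehat u(t)-U_\infty(t)}_2
 \longrightarrow0.
\]
The first term is the norm in \eqref{eq:main-physical}. The second gives
\eqref{eq:main-fourier} on every bounded range of frequencies. By
\eqref{eq:A-identities}, it also implies that, for every $R>0$,
\[
 \int_{\abs\xi>R}\xi^2\abs{\widehat u(t)}^2\dd\xi
 \longrightarrow\int_{\abs\xi>R}\xi^2A^2\dd\xi.
\]
The limit tends to zero as $R\to\infty$, so \eqref{eq:main-fourier} follows.
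The amplitude is unique because it is the $L^2$ limit of
$\abs{\widehat u(t)}$.

For the converse, \eqref{eq:main-physical} and the integrability of $A^2$ give
$\sup_{x_0}\int_{x_0}^{x_0+1}\abs{u(t)}^2\dd x\to0$. The Gagliardo--Nirenberg
inequality on unit intervals and the $H^1$ bound then give
$\norm{u(t)}_\infty\to0$.
\end{proof}

\begin{corollary}\label{cor:all-data}
Assume \eqref{eq:assumptions}. If $\cN'\geq0$ and $x\cW'(x)\geq0$, then for
every $u_0\in H^1(\R)$ the solution of \eqref{eq:main} is global and satisfies
\eqref{eq:main-fourier}--\eqref{eq:main-drift}. In particular, this holds for
\[
 i\partial_tu+\partial_x^2u=\beta\abs u^2u+g\abs u^lu,
 \qquad \beta>0,\quad g\geq0,\quad l\geq4.
\]
The same conclusion holds for every $\cW$ if $\cN'\geq0$ and
$\norm{u_0}_2^4\norm{\cW'}_1\leq3$, and for every $\cN$ and $\cW$ if
$\norm{u_0}_{H^1}$ is sufficiently small.
\end{corollary}

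\begin{proof}
Combine Proposition~\ref{prop:morawetz} with Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}\label{rem:sharpness}
Two features of the theorem are necessary. First, for $\cN(\rho)=2\rho$ and
$\cW=0$, Chen \cite{C2026} constructed data in $\bigcap_mH^m$, of any
prescribed nonzero mass, for which \eqref{eq:main-fourier} fails with every
time-independent $\omega$. Second, for $\beta<0$ equation \eqref{eq:cubic} has
solitons of arbitrarily small $H^1$ norm, so Corollary~\ref{cor:all-data}
fails even for small data.
\end{remark}

\begin{remark}\label{rem:scope}
Theorem~\ref{thm:main} gives no rate of convergence, and we do not prove that
every amplitude $A$ is attained. When the higher-order terms are focusing or
$\cW$ is not repulsive, it does not decide which large solutions are
dispersive, and it does not describe the others.
\end{remark}

\end{document}
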